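\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\G}{{\mathcal{G}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Prob}{{\mathbb{P}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Proof}{\noindent\emph{Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Exact Ground-State Entropy of the Random Vertex-Cover Problem at Large Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}



\begin{abstract}
The number of minimum vertex covers of a sparse random graph was estimated by Zhou and Zhou with the first-step replica-symmetry-breaking (1RSB) cavity method and a numerical cutoff. In this paper we prove that for every sufficiently large mean connectivity $c$ the ground-state entropy density exists and equals the 1RSB value, with no cutoff. It is $(4\log 2/e^2)\,W(ec/2)^3/c^2$ up to an error $c^{-3+o(1)}$, where $W$ is the Lambert function. Covers whose size exceeds the minimum by $o(N)$ have the same entropy density, so the limits of zero temperature and infinite size commute. The proof applies the cavity method rigorously to ensembles of clusters. A vanishing bias of these ensembles then shows that every near-optimal cluster, including those of the exact ground states, has the same internal entropy.
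\end{abstract}

\maketitle

%
% Introduction
%

A combinatorial optimization problem on a sparse random graph with $N$ vertices usually has exponentially many optimal solutions. The logarithm of their number, the ground-state entropy, is harder to control than the ground-state energy. One more constraint changes the energy by a bounded amount, but it may move the optimum to a distant region of configuration space and change the number of optima by an exponential factor. The free energy at positive temperature $T$ does not settle the matter either. Letting $N\to\infty$ before $T\to0$ counts all configurations whose energy is within $o(N)$ of the optimum, and this gives only an upper bound. The cavity method of spin-glass theory \cite{MP2001,MP2003} makes predictions for both quantities.

For the vertex-cover problem on random graphs of mean connectivity $c$, replica symmetry breaks at $c=e$ \cite{WH2000,WH2001}. The first-step replica-symmetry-breaking (1RSB) equations for the energy were studied in Ref.~\cite{WZ2006}. Zhou and Zhou \cite{ZZ} added cavity entropies to them and obtained a numerical estimate of the ground-state entropy, using a small cutoff to prevent divergences. Rigorous work has concerned the energy. Frieze \cite{Frieze} located it up to $o(1/c)$, and Bayati, Gamarnik and Tetali \cite{BGT} showed that its density converges. On random regular graphs its 1RSB value was proved by Ding, Sly and Sun for large degree \cite{DSS}, and recently for all degrees from $20$ on \cite{Reg20}. The M\'ezard-Parisi formula for diluted spin glasses is now a theorem \cite{OpenAI,Panchenko}, but it takes $N\to\infty$ first. Solutions have been counted in satisfiable problems, such as random $2$-SAT \cite{TwoSAT}, regular NAE-SAT \cite{SSZ} and $K$-SAT below condensation \cite{HLY}. To our knowledge, not even the existence of the ground-state entropy density of vertex covers has been proved for any $c>e$.

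In this paper we prove that the entropy of Ref.~\cite{ZZ} is exact for all large $c$, and we evaluate it asymptotically. Several tools are borrowed. The clusters come from the overlap gap of Refs.~\cite{CE,GS}, and their cores are of the kind used in Ref.~\cite{ART}. The description of a cluster by frozen vertices and matched free pairs appears in Refs.~\cite{WH2001,Wei,DSS}. We use cavity contraction in the manner of Talagrand \cite{Talagrand}, and the scheme of Aizenman, Sims and Starr \cite{ASS}. That the absence of condensation forces local convergence was shown for $K$-SAT solutions in Ref.~\cite{HLY}. What is new is the application of these ideas to ensembles of clusters held just below the optimum, and a biasing argument that passes from typical clusters to the exact ground states.

%
% Cavity formulas on trees
%

Let us first fix the notation. Each edge of the random graph $\G$ is present independently with probability $c/N$. A vertex cover is a set of vertices that meets every edge. We write $E^0$ for the size of a minimum vertex cover (MVC), $Z(\G)$ for the number of MVCs, and $S^0=\log Z(\G)$. The complement of a cover is an independent set, and $\alpha(\G)=N-E^0$ is the largest size of such a set. Throughout, $c$ is a large constant and $L=\log c$. Constants in $O(\cdot)$ may depend on $c$, while $\lesssim$ hides only absolute constants. The symbol $\epsilon_c$ denotes a quantity that tends to zero as $c\to\infty$, and $c^{p+}$ a quantity of modulus at most $c^{p+\epsilon_c}$. Unless stated otherwise $o(1)$ refers to $N\to\infty$, and ``w.h.p.'' means with probability $1-o(1)$.

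On a finite tree $\tau$ the cavity method is exact. Remove the edge $(i,j)$ and consider the branch that contains $j$. Let $\pi_{j|i}$ be the fraction of its MVCs that contain $j$, and $\Delta S_{j|i}$ the increase of $\log Z$ when $j$ is added to the rest of the branch. We say that $j$ \emph{warns} $i$, and put $m_{j|i}=1$, if $\pi_{j|i}=0$; otherwise $m_{j|i}=0$. Then $m_{j|i}=\prod_{k\in\partial j\backslash i}(1-m_{k|j})$, and $m_{j|i}$ is also the increase of $\alpha$ when $j$ is added. The update rules of Ref.~\cite{ZZ} depend on the warnings that $j$ receives from $\partial j\backslash i$:
\begin{equation}
\label{eq:rules}
\begin{array}{lll}
\text{none:} & \pi_{j|i}=0\ , & \Delta S_{j|i}=\sum_{k\in\partial j\backslash i}\log\pi_{k|j}\ ;\\[3pt]
\text{only one, from $k$:}\quad & \pi_{j|i}=e^{-\Delta S_{j|i}}\ ,\quad & \Delta S_{j|i}=\log\bigl(1+e^{-\Delta S_{k|j}}\prod_{l\in\partial j\backslash i,k}\pi_{l|j}\bigr)\ ;\\[3pt]
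\text{two or more:} & \pi_{j|i}=1\ , & \Delta S_{j|i}=0\ .
\end{array}
\end{equation}
The same rules applied to all of $\partial j$ give $\Delta S_j=\log[Z(\tau)/Z(\tau\backslash j)]$. The edge term $\Delta S_{(i,j)}=\log[Z(\tau)/Z(\tau\backslash(i,j))]$ equals $\log(e^{-\Delta S_{i|j}}+e^{-\Delta S_{j|i}})$ if $i$ and $j$ warn each other, and $\log[1-(1-\pi_{i|j})(1-\pi_{j|i})]$ otherwise. Since $\prod_jZ(\tau\backslash j)=\prod_{(i,j)}Z(\tau\backslash(i,j))$, we have
\begin{equation}
\label{eq:bethe}
\log Z(\tau)=\sum_j\Delta S_j-\sum_{(i,j)}\Delta S_{(i,j)}\ .
\end{equation}

Call a vertex \emph{uncovered}, \emph{free} or \emph{covered} according as it receives no warning, one warning, or at least two. The largest independent set containing $j$ exceeds the largest one avoiding $j$ by one minus the number of warnings. The three classes therefore consist of the vertices that lie in all, in some but not all, and in none of the maximum independent sets. The product rule shows that free vertices form pairs that warn each other, that all neighbors of an uncovered vertex are covered, and that a covered vertex is warned only by uncovered ones. A maximum independent set consists of the uncovered vertices together with an arbitrary maximum independent set of each free component. It contains one vertex of each pair.

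%
% 1RSB prediction and main result
%

We now state the 1RSB prediction. Let $\eta,\eta',\eta_1,\eta_2,\ldots$ be independent \emph{surveys} with a law $\nu$ on $[0,1]$ of mean $\bar\eta$. Let $A=\prod_{k\le D}(1-\eta_k)$, where $D$ is Poisson with mean $c$. For a re-weighting parameter $y\ge0$ put $\lambda=e^y$ and $\kappa=1-1/\lambda$. The survey equation \cite{WZ2006} is
\begin{equation}
\label{eq:SP}
\eta\stackrel{d}{=}\frac{\lambda A}{1+(\lambda-1)A}\ .
\end{equation}
To a solution we associate a free entropy $\Phi$, a density $x$ of independent sets, and a complexity $\Sigma$:
\begin{eqnarray}
\Phi&=&\E\log[1+(\lambda-1)A]-\frac c2\,\E\log(1-\kappa\eta\eta')\ ,\label{eq:Phi}\\
x&=&\bar\eta+\frac f2\ ,\qquad f=c\,\E\frac{\eta\eta'}{\lambda(1-\kappa\eta\eta')}\ ,\qquad \Sigma=\Phi-yx\ .\label{eq:x}
\end{eqnarray}
Let $\mathcal P$ be the set of laws with $\bar\eta\ge1.4L/c$ and $\E\eta^2\le10/c$, and let $U=[1.5L/c,\,2.5L/c]$.

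\begin{lemma}
\label{lem:SP}
For each $u\in U$ exactly one pair $(y,\nu)$ with $\nu\in\mathcal P$ satisfies Eq.~(\ref{eq:SP}) and $\lambda e^{-c\bar\eta}=u$. The law $\nu$ is continuous in $u$, and $y,x,\Sigma$ are Lipschitz in $u$. Moreover $dx/du\ge1/2$, and $\Sigma$ is strictly decreasing.
\end{lemma}

\Proof Put $\hat A=Ae^{c\bar\eta}$ and $\omega=u-e^{-c\bar\eta}\in[0,u]$. The right side of Eq.~(\ref{eq:SP}) becomes $u\hat A/(1+\omega\hat A)$. The Poisson formula $\E\prod_{k\le D}F(\eta_k)=e^{c\E F(\eta)-c}$ gives $\E\hat A=1$, $\E\hat A^2\le e^{10}$ and $\E\hat A^4\le e^{60}$. The image law therefore has mean
\begin{equation}
\label{eq:mean}
u-u\,\E\frac{\omega\hat A^2}{1+\omega\hat A}\ ,
\end{equation}
within $e^{10}u^2$ of $u$, and second moment at most $e^{10}u^2$. It thus lies in $\mathcal P$.

Couple two laws of $\mathcal P$, mark the second by a tilde, and write $\delta$ for differences and $\|\cdot\|$ for the $L^2$ norm. With $p=c\E\eta^2$ and $\tilde p=c\E\tilde\eta^2$,
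\[
\|\delta\hat A\|^2=(e^{p/2}-e^{\tilde p/2})^2+2\bigl(e^{(p+\tilde p)/2}-e^{c\E\eta\tilde\eta}\bigr)\lesssim c\|\delta\eta\|^2\ .
\]
Also $|\delta\omega|\le|\delta u|+c^{-0.4}\|\delta\eta\|$. Hence $u\hat A/(1+\omega\hat A)$ changes in norm by $\lesssim|\delta u|+u\sqrt c\,\|\delta\eta\|$. For fixed $u$ the map is a contraction of $\mathcal P$ in the quadratic Wasserstein distance, and its fixed points can be coupled with $\|\delta\eta\|\lesssim|\delta u|$. Equation~(\ref{eq:mean}) then gives $|\delta\bar\eta-\delta u|\lesssim u|\delta u|$.

If $\eta'$ is represented by the right side of Eq.~(\ref{eq:SP}), then
\begin{equation}
\label{eq:factor}
1+(\lambda-1)A(1-\eta)=[1+(\lambda-1)A]\,(1-\kappa\eta\eta')\ .
\end{equation}
It follows that
\begin{equation}
\label{eq:f}
f=c\,e^{-c\bar\eta}\,\E\frac{\eta\hat A}{1+\omega\hat A(1-\eta)}\ .
\end{equation}
The bounds above give $|\delta f|\lesssim Lc^{-0.4}|\delta u|$, so $dx/du\ge1/2$. By Eq.~(\ref{eq:factor}), the terms of first order in $\delta\eta$ cancel between the two parts of Eq.~(\ref{eq:Phi}). Since $\partial_y\Phi=x$, we get $\delta\Phi=x\,\delta y+O(\delta u^2)$. Thus $d\Sigma=-y\,dx$, where $y=\log u+c\bar\eta>0$. \done

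Each solution defines a random tree $\T$ carrying warnings. Take a Galton-Watson tree with Poisson($c$) offspring, and give the vertices at depth $R+1$ independent surveys $\eta_j$. Conditionally on the tree and the surveys, choose their warnings $m_j$ to their parents with probability proportional to
\begin{equation}
\label{eq:tree}
\lambda^{g}\prod_j\eta_j^{m_j}(1-\eta_j)^{1-m_j}\ .
\end{equation}
All other warnings follow from the product rule, and $g$ is the number of vertices of depth at most $R$ that receive no warning from their children. Summing over the last generation and using Eq.~(\ref{eq:SP}) shows that these laws are consistent in $R$. They therefore define $\T$.

Seen from a distinguished edge at the root, $\T$ consists of two independent copies of itself, whose root warnings $m,m'$ are re-weighted by $\lambda^{-mm'}$ given the surveys. This law is symmetric in the two ends, so the mass-transport principle \cite{AL} holds. It also shows that the root is free with probability $f$. The root is uncovered with probability $\bar\eta$.

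Let $K$ be the free component of the root, taken to be empty if the root is not free. If $|K|\ge2\ell$, some subtree made of $\ell$ matched pairs contains the root and receives no warning from its other children. The mean number of subtrees with $2\ell$ vertices containing the root is at most $e^{2\ell}c^{2\ell-1}$. Such a subtree contributes at most $\lambda^\ell$ to the weight (\ref{eq:tree}), and the normalization is at least one. Before this re-weighting it is unwarned with probability $e^{-2\ell c\bar\eta}$. Hence
\begin{equation}
\label{eq:tail}
\Prob(|K|\ge2\ell)\le c^{-1}\bigl(e^2c^2u\,e^{-c\bar\eta}\bigr)^\ell\le2^{-\ell}\ .
\end{equation}
The entropy
\begin{equation}
\label{eq:s}
s(u)=\E\Bigl[\frac{\log Z(K)}{|K|}\,;\ K\ne\emptyset\Bigr]
\end{equation}
is therefore a continuous function of $u$.

This is the entropy of Ref.~\cite{ZZ}. The recursion (\ref{eq:rules}) stops at any vertex with two incoming warnings. On a branch it thus explores only one free component of that branch, or the top vertex and one free component of each sub-branch. The branches have bounded density with respect to $\T$, so by Eq.~(\ref{eq:tail}) the explored set has finite mean size. The pair $(\pi_{j|i},\Delta S_{j|i})$ is then defined without a cutoff, and $\Delta S_{j|i}$ is integrable. Given the tree and its surveys, the law of this pair solves the 1RSB iteration of Ref.~\cite{ZZ}, whose weight $e^{-y\Delta E_{j|i}}$ is proportional to $\lambda^{m_{j|i}}$. The re-weighted Bethe entropy is $\E[\Delta S_o-\frac12\sum_{j\in\partial o}\Delta S_{(o,j)}]$, where $o$ is the root. In this expression the term of an uncovered vertex cancels the terms of its edges. Covered vertices and their remaining edges contribute zero. By Eq.~(\ref{eq:bethe}), each free component contributes the logarithm of its number of MVCs. Mass transport shows that the Bethe entropy equals $s(u)$.

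\begin{theorem}
\label{thm:main}
There is a constant $c_0$ such that the following holds for all $c\ge c_0$. The complexity $\Sigma$ has exactly one zero $u_*$ in $U$, and
\begin{equation}
\label{eq:main}
S^0/N\longrightarrow s(u_*)\qquad\text{in probability.}
\end{equation}
For any nonnegative sequence $\delta_N\to0$, the same limit holds if $S^0$ is replaced by the logarithm of the number of covers with at most $E^0+\delta_NN$ vertices. If $W$ solves $We^W=ec/2$, then
\begin{equation}
\label{eq:asym}
s(u_*)=\frac{4\log2}{e^2}\,\frac{W^3}{c^2}+c^{-3+}\ .
\end{equation}
\end{theorem}

Along the way we find that $E^0/N\to1-x(u_*)$. The proof first defines clusters and ensembles of clusters. It then shows that warnings at random vertices act additively inside a cluster (Lemmas~\ref{lem:path} and \ref{lem:add}). If no single cluster carries a positive share of the weight, these warnings also decorrelate, and typical clusters look locally like $\T$ (Lemmas~\ref{lem:decor} and \ref{lem:local}). The theorem follows by applying this to three ensembles.

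%
% Clusters
%

We begin with the geometry of large independent sets. In what follows the random graph may have $N+O(1)$ vertices and edge probability $c/N+O(N^{-2})$. The mean number of independent sets of size $xN$ is at most $e^{N\sigma(x)+O(1)}$, where
\[
\sigma(x)=x\log(e/x)-cx^2/2\ .
\]
The positive zero of $\sigma$ is $x_0=2W/c$, and $\sigma'(x)=-(1\pm\epsilon_c)L$ for $x=(2\pm\epsilon_c)L/c$. We use two results on the optimum. By Ref.~\cite{BGT}, $\alpha(\G)/N$ converges in probability to a constant $\rho$. By Ref.~\cite{Frieze}, $\rho=(2/c)(L-\log L+1-\log2\pm\epsilon_c)$, that is, $x_0-\epsilon_c/c\le\rho\le x_0$.

An independent set is \emph{large} if it has at least $(x_0-1/c)N$ vertices. Put $k=\lceil L/\sqrt{\log L}\,\rceil$. A \emph{core} is an independent set $C$ such that every vertex with a neighbor in $C$ has at least $k$ neighbors in $C$.

\begin{lemma}
\label{lem:good}
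With probability $1-O(N^{-10})$ the graph is good, meaning that:
\begin{enumerate}
\item[(a)] $\alpha(\G)=\rho N+o(N)$, and for each $x$ there are at most $e^{N\sigma(x)+o(N)}$ independent sets of size $xN$;
\item[(b)] for any two large sets $I,J$, either $|I\cap J|\le10N/c$, or both $|I\backslash J|$ and $|J\backslash I|$ are at most $10N/c$;
\item[(c)] every set of $n\le20N/c$ vertices spans at most $kn/4$ edges;
\item[(d)] every large set contains a core of size at least $(2-\epsilon_c)LN/c$.
\end{enumerate}
\end{lemma}

\Proof Part (a) follows from the inequalities of Azuma and Markov. Large sets then have densities $x\le x_0+o(1)$, with $\sigma(x)\le1.01L/c$. Let $H$ denote the binary entropy.

For (b), the mean number of pairs with densities $x,x'$ and intersection density $z$ has exponent at most
\[
\sigma(x)+\sigma(x')-\sigma(z)+xH(z/x)+x'H(z/x')\ .
\]
Suppose that $w=\min(z,x_0-z)\ge9/c$. Then $\sigma(z)\ge cz(x_0-z)/2\ge0.49Lw$, and each of the last two terms is at most $w\log(eL)+o(1)$. The exponent is at most $2.02L/c-0.48Lw<0$.

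For (c), the union bound is $\sum_n[(eN/n)(2ecn/kN)^{k/4}]^n$. As $k\log k\gg L$, the bracket is at most $\frac12(cn/20N)^{k/4-1}$, so the sum is $O(N^{-10})$.

For (d), start from a large set $I$. As long as some vertex has between $1$ and $k-1$ neighbors in the current set, delete those neighbors. If this stops within $\lceil3N/c\rceil$ steps, it leaves the required core. Otherwise there are $\lceil3N/c\rceil$ vertices outside $I$ with no neighbor in a subset of $I$ that omits at most $k\lceil3N/c\rceil$ vertices. The mean number of such configurations has exponent at most
\[
\sigma(x)+xH\Bigl(\frac{3k}{cx}\Bigr)+\frac3c\log\frac{ec}3-3\Bigl(x-\frac{3k}c\Bigr)\le(1+3-6+\epsilon_c)\frac Lc<0\ .
\]
\done

Graphs that are not good contribute $O(N^{-9})$ to the expectations below, and we ignore them. By (b), the condition $|I\cap J|>10N/c$ is an equivalence relation on large sets. Its classes $a,b,\ldots$ are the \emph{clusters}. Let $n_a$ be the largest size of a set in $a$, and call the sets of that size \emph{optimal}. Put $m_i^a=1$ if $i$ belongs to every optimal set of $a$, and $m_i^a=0$ otherwise.

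Fix a core $C$, as in (d), inside an optimal set of $a$. For $J\in a$ let $C_J=C\backslash J$, and let $N_J$ be the set of vertices of $J$ adjacent to $C$. By (b) both sets have at most $10N/c$ vertices. Each vertex of $N_J$ has at least $k$ neighbors in $C_J$. So (c) gives
\begin{equation}
\label{eq:exchange}
|N_J|\le|C_J|/3\ ,\qquad\text{and $(J\backslash N_J)\cup C_J$ is independent.}
\end{equation}
In particular $C$ lies in every optimal set of $a$. Consequently
\begin{equation}
\label{eq:apriori}
\bar m_a:=\frac1N\sum_im_i^a\ge(2-\epsilon_c)\frac Lc\ ,\qquad
Q_{ab}:=\frac1N\sum_im_i^am_i^b\le\frac{10}c\quad(a\ne b)\ .
\end{equation}

Call a cluster \emph{deep} if $n_a\ge(x_0-0.5/c)N$. Suppose that one good graph is obtained from another by adding boundedly many vertices with their edges, or boundedly many edges. Then (b) identifies each deep cluster of either graph with one cluster of the other, by deleting the new vertices or one end of each violated edge. We give the two clusters the same name.

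%
% Ensembles of clusters
%

An \emph{ensemble} is a probability measure on clusters of the form
\begin{equation}
\label{eq:ensemble}
\mu(a)=\frac1\Xi\exp\bigl[N\varphi(\tilde n_a/N)+t\,\tilde n_a\bigr]\ ,\qquad\tilde n_a=n_a+h\Psi_a\ .
\end{equation}
Here $t$ is uniform in $[0,1]$ and is counted as part of the disorder. The other ingredients may depend on $N$ and must satisfy three conditions.
\begin{enumerate}
\item[(1)] The function $\varphi$ is concave, with $0\le\varphi'\le1.1L$ and $|\varphi''|\le N^{1/3}$, and $\varphi'=1.1L$ to the left of $x_0-0.02/c$.
\item[(2)] The bias $h\ge0$ tends to zero.
\item[(3)] The observable $\Psi_a\in[0,2N]$ is invariant under relabeling the vertices. On deep clusters, the above modifications change it by $O(1+\text{number of edges added})$.
\end{enumerate}
We write $\av{\cdot}$ for the average over independent samples from $\mu$. Probabilities include the choice of a cluster $a$ from $\mu$.

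By Lemma~\ref{lem:good}(a), the clusters with $n_a=xN$ and $x\le x_0-0.4/c$ have total weight at most
\[
\exp\bigl\{N\bigl[1.01L(x_0-x)-1.1L(x_0-0.02/c-x)\bigr]+o(N)\bigr\}\ ,
\]
which is exponentially small. So only deep clusters matter. It follows that changing one edge between good graphs changes $\log\Xi$ and $\max_a\tilde n_a$ by $O(1)$. By the Efron-Stein inequality, both have variance $O(N)$ for each $t$.

Since $\Var_\mu(\tilde n)=\partial_t\av{\tilde n}$, the mean of this variance is $O(N)$. Thus $\tilde n_a-\av{\tilde n}=O(\sqrt N)$ in probability. By condition (1), the slope $\varphi'(\tilde n_a/N)+t$ is then within $o(1)$ of
\begin{equation}
\label{eq:y}
y=\varphi'(\av{\tilde n}/N)+t\ ,\qquad\text{and we put }\lambda=e^y\ .
\end{equation}
Consider a modification as above, with a number of edges bounded in probability, that changes $n_a$ by $g_a$. The new ensemble is
\begin{equation}
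\label{eq:cavity}
\mu'(a)\simeq\mu(a)\,\lambda^{g_a}/\av{\lambda^{g}}\ ,
\end{equation}
with an error in total variation that tends to zero in probability. The density of $\mu'$ is bounded in probability, so $\av{\tilde n}$ moves by $O(\sqrt N)$ and $y$ moves by $o(1)$.

To compute $g_a$ we must exclude long rearrangements inside a cluster. Call $I\in a$ \emph{$(\theta,r)$-stable} if $|I'|\le|I|+r+\theta|I\sd I'|$ for all $I'\in a$. We always take $\theta\le1/100$. In a deep cluster such a set has at least $(x_0-0.7/c)N-r$ vertices.

\begin{lemma}
\label{lem:path}
Fix $r\ge0$ and $\ell\ge1$, and let $i$ be a uniformly random vertex. In any ensemble, the probability that $i$ starts a path of $2\ell$ vertices inside $I\sd J$, for some $(1/100,r)$-stable sets $I,J\in a$, is at most $c^{\,r-\ell/2}+o(1)$.
\end{lemma}

\Proof The mean number of paths of $2\ell$ vertices from $i$ is at most $c^{2\ell-1}+o(1)$. Condition on the presence of one such path $P$. The graph $\G\backslash P$ is still a random graph, and the edges joining it to $P$ are independent of it. Let $C$ be the core of $a$ in $\G\backslash P$.

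Suppose that $P\subset I\sd J$, so that $|I\cap P|=|J\cap P|=\ell$. Apply Eq.~(\ref{eq:exchange}) to $I\backslash P$, and let $n=|C\backslash I|$. We obtain $I'\in a$ with $|I'|-|I|\ge2n/3-\ell$ and $|I\sd I'|\le4n/3+\ell$. Stability gives $n\le2(r+\ell)$, and the same holds for $J$. Every vertex of $C$ adjacent to $P$ is missing from $I$ or from $J$. So at most $4(r+\ell)$ vertices of $C$ are adjacent to $P$.

For a fixed cluster of $\G\backslash P$, the number of such vertices is binomial with mean at least $(4-\epsilon_c)\ell L$. Chernoff's bound shows that the event has probability at most $L^{4(r+\ell)}c^{-(4-\epsilon_c)\ell}$. Adding $P$ raises each $n_a$ by an amount between $0$ and $\ell$. Outside an event of probability $o(1)$, it therefore multiplies $\mu(a)$ by at most $(1+o(1))(ec^{1.1})^\ell$. The product of the three bounds is at most $c^{\,r-\ell/2}+o(1)$. \done

\begin{lemma}
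\label{lem:add}
Choose a fixed number $r$ of vertices uniformly at random. In any ensemble, w.h.p.\ the following holds for every subset $S$ of them: the largest member of $a$ that avoids $S$ has size $n_a-\sum_{i\in S}m_i^a$.
\end{lemma}

\Proof Let $I$ be optimal and let $I_S$ be a largest member of $a$ avoiding $S$. All these sets are $(0,r)$-stable. By Lemma~\ref{lem:path}, with probability tending to one as $N\to\infty$ and then $\ell\to\infty$, the component of each chosen vertex in each $I\sd I_S$ has radius at most $2\ell$. The components of different chosen vertices are then w.h.p.\ far apart and of size $o(N)$. Flipping such components in $I$ or in $I_S$ gives members of $a$.

For a component $B$ put $d(B)=|B\cap I|-|B\backslash I|$. For $i\in S\cap I$ let $B_i$ be its component in $I\sd I_S$. The set $I\sd B_i$ avoids $i$, so $d(B_i)\ge m_i^a$. Flipping all the $B_i$ in $I_S$ gives $|I_S|+\sum_id(B_i)\le n_a$. Since $m_i^a=0$ for $i\notin I$, this proves the upper bound.

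Now let $B_i'$ be the component of $i\in S\cap I$ in $I\sd I_{\{i\}}$. Flipping it in $I_{\{i\}}$ shows that $d(B_i')\le n_a-|I_{\{i\}}|=m_i^a$. Flipping all the $B_i'$ in $I$ gives a set that avoids $S$ and proves the lower bound. \done

Attach a bounded graph $P$ to randomly chosen old vertices. By Lemma~\ref{lem:add}, w.h.p.\ the largest member of $a$ whose trace on $P$ is a given independent set $P'$ has size
\begin{equation}
\label{eq:gain}
n_a+|P'|-\sum_{j\ \text{old neighbor of}\ P'}m_j^a\ .
\end{equation}
Thus an old neighbor with $m_j^a=1$ acts on $P$ as a pendant leaf, and the other old neighbors have no effect. In particular a single new vertex $i$ has
\[
g_a=m_i^a=A^a:=\prod_{j\in\partial i}(1-m_j^a)\ .
\]
In the same way, new edges $(i,j)$ between random old vertices give $g_a=-\sum m_i^am_j^a$. Including one more random vertex in Lemma~\ref{lem:add} shows that $m_j^a$ is unchanged at all but $o(N)$ old vertices. So $\bar m_a$ changes by $o(1)$.

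We call an ensemble \emph{spread}, along some sequence of $N$, if $\max_a\mu(a)\to0$ in probability. By Eq.~(\ref{eq:cavity}), this property survives the deletion of a fixed number of vertices.

\begin{lemma}
\label{lem:decor}
In a spread ensemble, the variables $m_i^a$ at any fixed number of random vertices are asymptotically independent under $\mu$. There is a random $u_N\in U$ such that $y$ and the empirical law of the marginals $\av{m_i}$ approach $y(u_N)$ and $\nu(u_N)$ in probability. Moreover $y\le1.05L$ w.h.p.
\end{lemma}

\Proof For a symmetric function $F_{ab}$, let $F^\circ$ be its projection in $L^2(\mu\otimes\mu)$ orthogonal to all functions of the form $q_a+q_b$. Write $\|\cdot\|$ for the norm of this space, and $\E_\partial$ for the average over the neighbors of new vertices. Define
\[
X=\frac1{N^2}\sum_{i,j}\Cov(m_i,m_j)^2=\|Q^\circ\|^2\ ,\qquad V=\Var(\bar m)\ ,\qquad Y=\|\Omega^\circ\|^2\ ,
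\]
where variances and covariances refer to $\mu$, and
\[
\Omega_{ab}=\lambda^2\,\E_\partial A^aA^b=\lambda^2e^{-c(\bar m_a+\bar m_b-Q_{ab})}+o(1)\ .
\]
By Eq.~(\ref{eq:apriori}), $\lambda e^{-c\bar m_a}\le c^{-0.9+}$, and $\Omega_{ab}\le c^{-1.8+}$ for $a\ne b$. The diagonal $a=b$ has vanishing mass. A subscript $d$ will indicate that the last $d$ vertices have been deleted. We prove three inequalities.

First add two vertices $i,j$. The covariance of two binary variables is the determinant of their joint law. So Eq.~(\ref{eq:cavity}) gives, up to $o(1)$,
\[
\Cov'(m_i,m_j)=\lambda^2\Cov(A_i,A_j)\big/\av{\lambda^{A_i+A_j}}^2\ .
\]
The denominator is at least one, and $\lambda^4\E_\partial\Cov(A_i,A_j)^2=Y$. By symmetry between the vertices,
\begin{equation}
\label{eq:one}
\E X_d\le\E Y_{d+2}+o(1)\ .
\end{equation}

Next write $Q_{ab}=Q^\circ_{ab}+q_a+q_b$, where $q_a=\sum_b\mu(b)Q_{ab}-\av Q/2$. By Eq.~(\ref{eq:apriori}), w.h.p.\ $|cq_a|\le11$ for all $a$ and $|cQ^\circ_{ab}|\le32$ for $a\ne b$. Hence $\Omega_{ab}=\gamma_a\gamma_be^{cQ^\circ_{ab}}+o(1)$ with $\gamma_a=\lambda e^{-c\bar m_a+cq_a}\le c^{-0.9+}$, and
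\[
Y^{1/2}\le\Var(\gamma)+c^{-0.8+}X^{1/2}+o(1)\ .
\]
Now $\Var(\gamma)\le c^{0.2+}[V+\Var(q)]$. Also, by the Cauchy-Schwarz inequality,
\[
\Var(q)=\frac1{N^2}\sum_{i,j}\av{m_i}\av{m_j}\Cov(m_i,m_j)\le\av Q\,X^{1/2}\le\frac{11}c\,X^{1/2}\ .
\]
Therefore
\begin{equation}
\label{eq:two}
Y\le c^{-1.6+}X+c^{0.4+}V^2+o(1)\ .
\end{equation}

Finally add one vertex $i$, and put $\zeta=\av{\lambda^A}\ge1$ and $\xi=\lambda\Cov(\bar m,A)$. Up to $o(1)$, the new covariance of $\bar m$ and $m_i$ is $\xi/\zeta^2$. Let $V'$ be the new variance of $\bar m$. Since $V$ is the average of $\Cov(\bar m,m_j)$ over the vertices $j$, symmetry gives $\E V_d^2=\E[V'\xi/\zeta^2]+o(1)$, with the right side computed from the graph $d+1$. We have
\[
\E_\partial\xi=\lambda\Cov(\bar m,e^{-c\bar m})+o(1)\le o(1)\ ,\qquad\E_\partial\xi^2\le VY^{1/2}\ .
\]
With $\Gamma_a=(\bar m_a-\av{\bar m})^2$ we also have $V/\zeta\le V'\le V+\lambda\av{\Gamma A}$, up to $o(1)$. Hence
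\[
|V'/\zeta^2-V|\le3\lambda\av AV+\lambda\av{\Gamma A}+o(1)\ .
\]
By the bound on $\Omega$, the right side has root mean square at most $c^{-0.9+}V+o(1)$ under $\E_\partial$. Using $V^{3/2}Y^{1/4}\le V^2+Y$, we obtain
\begin{equation}
\label{eq:three}
\E V_d^2\le c^{-0.9+}\,\E\bigl(V_{d+1}^2+Y_{d+1}\bigr)+o(1)\ .
\end{equation}

Let $X_*=\sup_d\limsup_N\E X_d$ and $V_*=\sup_d\limsup_N\E V_d^2$. Equations (\ref{eq:one})--(\ref{eq:three}) give
\[
X_*\le c^{-1.6+}X_*+c^{0.4+}V_*\ ,\qquad V_*\le c^{-2.5+}X_*+c^{-0.5+}V_*\ .
\]
Thus $X_*+cV_*\le c^{-0.5+}(X_*+cV_*)$, and $X_*=0$. Any function $F$ of the cluster satisfies $N^{-1}\sum_i\Cov(F,m_i)^2\le\Var(F)X^{1/2}$. Induction on the number of vertices gives the asserted independence; compare Ref.~\cite{BC}.

Applied to $F=\lambda^g$, the same inequality shows that adding vertices moves the empirical law $\nu_N$ of the marginals by $o(1)$. Two new vertices have marginals given, up to $o(1)$, by the right side of Eq.~(\ref{eq:SP}) with independent inputs from $\nu_N$. By symmetry, the mean square difference between $\nu_N$ and its image under Eq.~(\ref{eq:SP}) therefore vanishes on every continuous test function. So every limit in law of $(y,\nu_N)$ is supported on solutions of Eq.~(\ref{eq:SP}).

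By Eq.~(\ref{eq:apriori}), these solutions have $(2-\epsilon_c)L/c\le\bar\eta\le x_0$ and $\E\eta^2\le10/c$. Hence $\nu\in\mathcal P$ and $u=\lambda e^{-c\bar\eta}\le c^{-0.9+}$. Equation~(\ref{eq:mean}) then gives $u=(2\pm\epsilon_c)L/c\in U$, and $y=\log u+c\bar\eta\le(1+\epsilon_c)L$. By Lemma~\ref{lem:SP}, we may take for $u_N$ the point of $U$ nearest to $\lambda e^{-c\av{\bar m}}$. \done

%
% Counting inside a cluster
%

We next express the number of sets in a cluster through local observables. Fix integers $r$ and $\Delta$, and let $I$ be an independent set. A \emph{flip} of $I$ is a connected set $B$ of at most $r$ vertices such that $I\sd B$ is independent and has size $|I|$. A \emph{block} of $I$ is a component, with at most $r$ vertices, of the subgraph induced by the union of all flips. For a block $K$, let $z(K)$ be the number of its independent subsets of size $|I\cap K|$. A vertex is \emph{tame} if all vertices within distance $2r+1$ of it have degree at most $\Delta$. Define
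\[
S(I)=\sum_{\text{blocks }K}\ \sum_{\text{tame }i\in K}\frac{\log z(K)}{|K|}\ .
\]
Let $b(I,J)$ be the number of tame vertices of $I\sd J$ that do not lie in a block $K$ of $I$ with $|J\cap K|=|I\cap K|$.

The contribution of a vertex to $S$ or $b$ lies in $[0,1]$ and depends only on its ball of radius $2r+1$. By tameness, adding an edge or an isolated vertex, or changing $I$ or $J$ at one vertex, changes $S$ and $b$ by at most a constant $\Lambda=\Lambda(r,\Delta)$.

Distinct blocks are not adjacent, and no vertex of a block $K$ has a neighbor in $I\backslash K$. The blocks can therefore be rearranged independently, and
\begin{equation}
\label{eq:lower}
\#\{\text{independent sets of size }|I|\}\ge e^{S(I)}\ .
\end{equation}
Conversely, $J$ is determined by its traces on the blocks with $|J\cap K|=|I\cap K|$, together with the rest of $I\sd J$. If at most $\delta N$ vertices are not tame and $\delta+\delta'\le1/2$, this gives
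\begin{equation}
\label{eq:upper}
\#\{J:b(I,J)\le\delta'N\}\le\exp\bigl[S(I)+\delta N+NH(\delta+\delta')\bigr]\ .
\end{equation}

\begin{lemma}
\label{lem:local}
In a spread ensemble, $n_a/N-x(u_N)\to0$ in probability. For each $\delta>0$ there are $r$, $\Delta$ and $\theta>0$, independent of the ensemble, such that w.h.p.\ at most $\delta N$ vertices are not tame, and
\[
\limsup_N\frac1N\,\E\Bigl\langle\max_{I,J}\bigl[\,|S(I)-Ns(u_N)|+b(I,J)\bigr]\Bigr\rangle\le\delta\ .
\]
The maximum is over the $(\theta,0)$-stable sets $I,J\in a$.
\end{lemma}

\Proof Put $R=2r+1$. The balls of radius $R$ about two random vertices converge to independent Galton-Watson trees. Condition on these balls and remove them. What remains is a random graph with a spread ensemble, and with the same $u_N$ up to $o(1)$. The vertices at depth $R$ have independent, asymptotically Poisson sets of neighbors in it.

By Lemma~\ref{lem:decor}, the values $m_j^a$ at these neighbors are asymptotically independent, with marginals drawn from $\nu(u_N)$. By Eqs.~(\ref{eq:cavity}) and (\ref{eq:gain}), restoring the balls re-weights them exactly as in Eq.~(\ref{eq:tree}). So, given $u_N$, the two balls with their incoming warnings are asymptotically independent copies of the top of $\T$.

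By Eq.~(\ref{eq:gain}), the traces of the optimal sets of $a$ on a ball are those of the maximum independent sets of a finite tree, namely the ball with a leaf attached for each incoming warning. The classes uncovered, free and covered thus tell which vertices of the ball lie in all, some or none of the optimal sets. In particular, a free component of the center with at most $r$ vertices is a component of the set of all vertices on which the optimal sets disagree.

The independence of the two balls gives convergence in mean square of averages over the vertices. The densities of the uncovered and free classes approach $\bar\eta$ and $f$. The average of $\log Z(K)/|K|$, restricted to $|K|\le r$, approaches the corresponding truncation of Eq.~(\ref{eq:s}). An optimal set contains half of each such component. Letting $r\to\infty$ and using Eq.~(\ref{eq:tail}) proves the first claim.

Now let $I,J$ be optimal. A flip of $I$ produces another optimal set, so it consists of free vertices. A center that is not free therefore contributes nothing to $S(I)$ or $b(I,J)$. Suppose that the center has a free component $K$ with $|K|\le r$. Each vertex of $K$ lies in a flip, namely its component in the symmetric difference of $I\cap K$ and a suitable maximum independent set of $K$. So $K$ is a block, $z(K)=Z(K)$, and $|J\cap K|=|I\cap K|$. A tame center then contributes $\log Z(K)/|K|$ to $S(I)$ and nothing to $b(I,J)$. Choose $r$, and then $\Delta$, so that the fraction of vertices with $|K|>r$ or not tame is much smaller than $\delta$.

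It remains to pass from optimal to stable sets. Fix an optimal set $I_0$. For a $(\theta,0)$-stable set $I$, let $B$ be the union of the components of $I\sd I_0$ that meet the ball. Ball sizes are uniformly integrable. So by Lemma~\ref{lem:path} we can choose $\ell$, and then $\theta$, such that with probability as close to one as we wish the following holds for all stable $I$: the set $B$ lies within distance $R+2\ell$ of the center, and $|B|<1/\theta$.

Optimality of $I_0$ gives $|I\cap B|\le|I_0\cap B|$. Stability of $I$ gives $|I_0\cap B|-|I\cap B|\le\theta|B|<1$. Hence $I_0\sd B$ is optimal, and it agrees with $I$ on the ball. The contributions of the center are thus those found above. \done

%
% Proof of the theorem
%

\noindent\emph{Proof of Theorem~\ref{thm:main}.} The first ensemble bounds the number of clusters near the optimum. Take $\varphi(x)=1.1Lx$ and $h=0$. The largest weight is $e^{-F(t)}$, where
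\[
F(t)=\log\sum_a\exp\{-(1.1L+t)[\alpha(\G)-n_a]\}\ .
\]
This function is nonnegative and nonincreasing in $t$, and $F(1)$ has variance $O(N)$. If $\E F(1)/N$ stayed away from zero along a subsequence, the ensemble would be spread there. But $y\ge1.1L$, contrary to Lemma~\ref{lem:decor}. So $F(1)=o(N)$ in probability. W.h.p., for all $\varepsilon\ge0$,
\begin{equation}
\label{eq:few}
\#\{a:n_a\ge\alpha(\G)-\varepsilon N\}\le\exp[(1.1L+1)\varepsilon N+o(N)]\ .
\end{equation}

The other two ensembles are held just below the optimum. Let $z_N=\E\max_a\tilde n_a/N$, which tends to $\rho$. For $N^{-1/4}\le\varepsilon\le0.005/c$, choose $\varphi$ as in condition (1) with
\begin{equation}
\label{eq:barrier}
\varphi=0\ \text{ on }[z_N-\varepsilon/2,\infty)\ ,\qquad\varphi'=1.1L\ \text{ on }(-\infty,z_N-\varepsilon]\ .
\end{equation}
When $\varepsilon$ is fixed we use $\rho$ in place of $z_N$, so that $\varphi$ does not depend on $N$.

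Such an ensemble is spread. To see this, let $\chi\ge0$ be continuous, equal to one on $[0,1]$ and zero beyond $2$. A new vertex has marginal at most $\lambda\av A+o(1)$, and adding it changes $y$ by $o(1)$. Symmetry and Eq.~(\ref{eq:apriori}) give
\[
\frac Lc\,\E\chi(y)\le\E\bigl[\chi(y)\av{\bar m}\bigr]\le\E\bigl[\chi(y)\lambda\av{e^{-c\bar m}}\bigr]+o(1)\le c^{-2+}\,\E\chi(y)+o(1)\ .
\]
So $y>1$ w.h.p., which forces $\av{\tilde n}/N<z_N-\varepsilon/2+o(\varepsilon)$. The heaviest cluster maximizes $\tilde n_a$, and this maximum is $Nz_N+O(\sqrt N)$ in probability. Since $\E\Var_\mu(\tilde n)=O(N)$ and $\varepsilon N\gg\sqrt N$, its weight tends to zero.

Lemma~\ref{lem:decor} now gives $\varphi'(\av{\tilde n}/N)<1.1L$. So a sampled cluster satisfies w.h.p.
\begin{equation}
\label{eq:near}
\tilde n_a\ge(z_N-2\varepsilon)N\ .
\end{equation}
By Lemma~\ref{lem:local}, $|x(u_N)-\rho|\le2\varepsilon+o(1)$ w.h.p. As $\varepsilon$ is arbitrary, Lemma~\ref{lem:SP} provides a unique $u_*\in U$ with $x(u_*)=\rho$. It also gives $u_N=u_*+O(\varepsilon)+o(1)$.

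The second ensemble has $h=0$ and $\varepsilon$ fixed. It shows that $\Sigma(u_*)=0$. Start from the graph with $N$ vertices and edge probability $c/(N+1)$. The system of size $N+1$ is obtained by adding one vertex. The system of size $N$ is obtained by adding an asymptotically Poisson($c/2$) number of random edges.

Replacing $N$ by $N+1$ in the definitions does not affect the deep clusters. It changes the exponent in Eq.~(\ref{eq:ensemble}) by $\varphi(x)-x\varphi'(x)+o(1)$, where $x=n_a/N$. The changes of $\log\Xi$ are uniformly integrable. So Eq.~(\ref{eq:cavity}) and Lemmas~\ref{lem:add}--\ref{lem:local} give, with $x=x(u_N)$,
\begin{eqnarray*}
\E\log\Xi_{N+1}-\E\log\Xi_N&=&\E\bigl[\varphi(x)-x\varphi'(x)+\Phi(u_N)\bigr]+o(1)\\
&=&\E\bigl[\varphi(x)+tx+\Sigma(u_N)\bigr]+o(1)\\
&=&\rho/2+\Sigma(u_*)+O(\varepsilon)+o(1)\ .
\end{eqnarray*}
On the other hand, an optimal cluster alone gives $\log\Xi_N\ge t\alpha(\G)$. Equations (\ref{eq:few}) and (\ref{eq:near}) give $\log\Xi_N\le t\alpha(\G)+O(\varepsilon)N$ w.h.p. Hence $\E\log\Xi_N/N=\rho/2+O(\varepsilon)+o(1)$. Summing the increments and letting $\varepsilon\to0$ yields $\Sigma(u_*)=0$. By Lemma~\ref{lem:SP} there is no other zero.

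The third ensemble reaches the exact ground states. Fix a small $\delta>0$, and take $r,\Delta,\theta$ from Lemma~\ref{lem:local}. Define
\[
\psi(I,J)=|S(I)-Ns(u_*)|+b(I,J)\ ,\qquad
\Psi_a=\max_{I,J\in a}\bigl[\psi(I,J)-M(2n_a-|I|-|J|)\bigr]\ ,
\]
where $M=\max(2\Lambda/\theta,20c)$. Then $0\le\Psi_a\le2N$. A maximizing pair consists of $(\theta,0)$-stable sets, because $\psi$ changes by at most $2\Lambda$ per vertex. Each of these sets has at least $n_a-0.1N/c$ vertices. On a deep cluster the pair can therefore be transferred between modified graphs by deleting the new vertices or one end of each new edge. This proves condition (3).

Use Eq.~(\ref{eq:barrier}) with $\varepsilon=N^{-1/4}$, and take $h=(\delta_N+\varepsilon)^{1/2}$. Then $u_N\to u_*$, and Lemma~\ref{lem:local} gives $\E\av\Psi\le(\delta+o(1))N$. With probability at least $1/3$, a sampled cluster thus satisfies both $\Psi_a\le2\delta N$ and Eq.~(\ref{eq:near}). For such a cluster
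\[
(z_N-2\varepsilon)N\le\tilde n_a\le\alpha(\G)+2h\delta N\ .
\]
Both $\alpha(\G)$ and $\max_b\tilde n_b$ fluctuate by only $O(\sqrt N)$. It follows that w.h.p.
\[
\max_b\,(n_b+h\Psi_b)\le\alpha(\G)+(2h\delta+3\varepsilon)N\ .
\]
Since $\delta_N+\varepsilon=o(h)$, w.h.p.\ \emph{every} cluster with $n_b\ge\alpha(\G)-\delta_NN$ has $\Psi_b\le(2\delta+o(1))N$.

Let $J$ be any independent set with $|J|\ge\alpha(\G)-\delta_NN$, and let $I$ be an optimal set of its cluster. We have shown that $\psi(I,J)\le3\delta N$. Taking $I=J$ to be a maximum independent set, Eq.~(\ref{eq:lower}) gives $S^0\ge N[s(u_*)-3\delta]$. By Eq.~(\ref{eq:upper}), each cluster contains at most $\exp\{N[s(u_*)+4\delta+H(4\delta)]\}$ such sets $J$. By Eq.~(\ref{eq:few}), only $e^{o(N)}$ clusters contain any. Letting $\delta\to0$ proves Eq.~(\ref{eq:main}) and its extension to near-minimum covers.

It remains to evaluate $s(u_*)$. Since $x(u_*)=\rho$, we have $u_*=(2\pm\epsilon_c)L/c$. Equations (\ref{eq:mean}) and (\ref{eq:f}) give
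\[
\bar\eta=u_*+c^{-2+}\ ,\qquad f=c\bar\eta e^{-c\bar\eta}(1+c^{-1+})=c^{-2+}\ .
\]
The first term of Eq.~(\ref{eq:Phi}) is $\E\log(1+\omega\hat A)=\bar\eta+c^{-2+}$. For $0\le v\le1$ we have $0\le-\log(1-\kappa v)-\kappa v\le yv^2$. As $\E\eta^2\lesssim u_*^2$, the second term is $c\bar\eta^2/2+c^{-2+}$. Also $yx=\bar\eta\log\bar\eta+c\bar\eta^2+c^{-2+}$. Thus $0=\Sigma(u_*)=\sigma(\bar\eta)+c^{-2+}$, and $\bar\eta=x_0+c^{-2+}$.

By Eq.~(\ref{eq:tail}), $\Prob(|K|\ge4)=c^{-3+}$. A single pair has two MVCs, so $s(u_*)=\frac12f\log2+c^{-3+}$. Substituting $e^{-cx_0}=x_0^2/e^2$ and $x_0=2W/c$ gives Eq.~(\ref{eq:asym}). \done

%
% Conclusion
%

In summary, for all large $c$ the ground-state entropy density of the random vertex-cover problem exists and is given by the 1RSB cavity method at zero complexity. It comes entirely from finite trees of free pairs, and to leading order from isolated pairs, which makes it asymptotic to $(4\log2/e^2)(\log c)^3/c^2$. Because these trees are finite, the cavity entropies need no cutoff.

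The theorem also identifies the low-temperature limit. The sum of $e^{-(|C|-E^0)/T}$ over all covers $C$ is at least $e^{S^0}$. It is at most $2^Ne^{-\varepsilon N/T}$ plus the number of covers within $\varepsilon N$ of the minimum. So $N^{-1}$ times its logarithm tends to $s(u_*)$ when $N\to\infty$ and then $T\to0$, and no gap remains between the low-temperature and ground-state entropies.

We have not computed $c_0$, and the proof needs the overlap gap and the cores of Lemma~\ref{lem:good}. It does not cover the range $e<c<c_0$, where further steps of replica symmetry breaking may be needed. We therefore make no claim about the moderate connectivities simulated in Ref.~\cite{ZZ}.

\end{document}
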